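\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs,fullpage,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fS}{\mathfrak S}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bF}{\mathbf F}
\newcommand{\bK}{\mathbf K}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
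\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Pf}{Pf}

\title{The distribution of $a$-numbers of hyperelliptic curves in characteristic five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $q$ be any power of $5$. We determine the limiting distribution of the
$a$-number of a random hyperelliptic curve over $\F_q$ as the genus tends to
infinity with $q$ fixed. In particular, the proportion of ordinary curves tends
to $(1-q^{-1})(1-q^{-3})$. Over $\F_5$ this is $0.7936$, the value observed
experimentally by Cais, Ellenberg, and Zureick-Brown. The $a$-number is read off
from a symplectic bundle of rank four on the projective line, and we show that
these bundles are equidistributed, also under congruence conditions on the curve.
The proof reduces the problem to one bilinear equation in four polynomials, which
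lies at the square-root barrier of the circle method. We evaluate the minor arcs
using unipotent dynamics and a mass formula.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $k=\F_q$ be a finite field of odd characteristic $p$. For a squarefree
$f\in k[x]$ of degree $2g+1$ or $2g+2$, let $X_f$ be the curve $y^2=f(x)$ of genus
$g$, and let $a(X_f)$ be the $a$-number of its Jacobian. This invariant equals the
nullity of the Cartier operator on $H^0(X_f,\Omega^1)$ \cite{Oda}, and it is zero
exactly when $X_f$ is ordinary. Denote by $\rho_{q,D}(a)$ the proportion of monic
squarefree $f$ of degree $D$ for which $a(X_f)=a$.
Cais--Ellenberg--Zureick-Brown \cite[\S1]{CEZB} ask whether $\rho_{q,D}(0)$ has a
limit as $D\to\infty$ with $q$ fixed, and what its value is. They raise the same
question for the whole distribution of the $a$-number.

Their model of random $p$-divisible groups is ordinary with probability
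$\prod_{j\ge1}(1-q^{1-2j})$. Their computations with hyperelliptic curves point to
other limits, namely $2/3$ over $\F_3$ and $0.7936$ over $\F_5$. In characteristic
$3$ the Cartier matrix is linear in $f$. Garton--Thunder--Weir \cite{GTW} use this
to find the exact distribution for cubefree polynomials, and deduce estimates for
squarefree ones. Sankar \cite{Sankar} studies the question for Artin--Schreier
curves and for superelliptic curves in characteristic $2$. In characteristic $5$
the Cartier matrix is quadratic in $f$, and we know of no earlier proof that the
limit over $\F_5$ exists.

We answer the question for every finite field of characteristic $5$.

\begin{theorem}\label{thm:main}
Let $q$ be a power of $5$. Then
\[
 \lim_{D\to\infty}\rho_{q,D}(0)=(1-q^{-1})(1-q^{-3}),
\]
and for every $a\ge1$,
\[
 \lim_{D\to\infty}\rho_{q,D}(a)
 =(1-q^{-3})(1-q^{-4})\sum_{\substack{3a-3\le e\le4a-3\\ e\ne4a-4}}q^{-e}.
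\]
These limits have sum $1$.
\end{theorem}

The case $q=5$ confirms the observation in \cite[\S1]{CEZB}.

\begin{corollary}
The proportion of monic squarefree $f\in\F_5[x]$ of degree $D$ for which $X_f$ is
ordinary tends to $496/625=0.7936$.
\end{corollary}

\begin{remark}
The probability of $a$-number $a\ge2$ in Theorem~\ref{thm:main} has order
$q^{3-3a}$. In the model of \cite{CEZB} it has order $q^{-a(a+1)/2}$, which is much
smaller for large $a$.
\end{remark}

We deduce Theorem~\ref{thm:main} from a statement about vector bundles. The
polynomials $Q$ for which Cartier kills $Q\,dx/y$ form a lattice over $k[x^p]$.
This lattice is used for $p=3$ in \cite{GTW}, and for all odd $p$ by Chidambaram
\cite[\S3]{Chi}, who expresses $a(X_f)$ through its successive minima and writes
out Raynaud's alternating pairing \cite[\S4.1]{Raynaud} on it. For $p=5$ it extends
to a symplectic bundle
\[
 \mathscr L_f\simeq\cO(\lambda_1)\oplus\cO(-\lambda_1)\oplus
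 \cO(\lambda_2)\oplus\cO(-\lambda_2),\qquad \lambda_1\ge\lambda_2\ge0,
\]
on $\mathbf P^1$, with $a(X_f)=\lambda_1+\lambda_2$; see \S\ref{subsec:bundle}. We
call $\lambda=(\lambda_1,\lambda_2)$ its \emph{type}. Put $c_q=(1-q^{-3})(1-q^{-4})$
and
\begin{equation}\label{eq:P}
 \mathsf P_q(\lambda)=
 \begin{cases}
 (1-q^{-1})(1-q^{-3}),&\lambda_1=\lambda_2=0,\\
 c_q\,q^{3-4\lambda_1},&\lambda_1>\lambda_2=0,\\
 c_q\,q^{3-6\lambda_1},&\lambda_1=\lambda_2>0,\\
 c_q(1+q^{-1})\,q^{4-4\lambda_1-2\lambda_2},&\lambda_1>\lambda_2>0.
 \end{cases}
\end{equation}
This is the probability distribution that weights each symplectic bundle inversely
to its number of automorphisms.

For a place $v$ of $k(x)$, let $\cO_v$ be the completed local ring, with Haar
measure of total mass $1$. For $f$ of degree at most $2g+2$, set $f_v=f$ if $v$ is
finite and $f_\infty=x^{-2g-2}f$. Thus $f$ is squarefree of degree $2g+1$ or $2g+2$
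exactly when $\ord_vf_v\le1$ for all $v$. We then call $f$ \emph{smooth}.

\begin{theorem}\label{thm:types}
Let $q$ be a power of $5$. For each place $v$, let $C_v$ be a compact open subset of
$\{\phi\in\cO_v:\ord_v\phi\le1\}$, equal to this whole set for all but finitely
many $v$. Fix a type $\lambda$. As $g\to\infty$, the number of $f$ such that
$f_v\in C_v$ for all $v$ and $\mathscr L_f$ has type $\lambda$ is
\[
 \bigl(\mathsf P_q(\lambda)+o(1)\bigr)\,q^{2g+3}\prod_v\vol(C_v).
\]
\end{theorem}

The first step of the proof eliminates $f$. Symplectic bases of the bundles
$\mathscr L_f$ turn out to be the nondegenerate solutions of
\begin{equation}\label{eq:wronskian}
 Q_1Q_2'-Q_1'Q_2+Q_3Q_4'-Q_3'Q_4=0,
\end{equation}
which is the classical equation of contact curves in $\mathbf P^3$ \cite{Bryant}.
In degree $d$, the expected number of solutions and the typical size of the
associated exponential sum both have order $q^{2d}$. The minor arcs therefore
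contribute a main term. We show that they account for exactly the degenerate
solutions.

To do so, we express the exponential sum as a lattice point count along an
expanding unipotent orbit for $\SO_{10}$. The use of homogeneous dynamics at this
barrier goes back to Marklof \cite{Marklof} and Eskin--Margulis--Mozes \cite{EMM}.
We apply the polynomial divergence method of Ratner \cite{Ratner} and
Margulis--Tomanov \cite{MT}; see \cite{MS} for its use in positive characteristic.
No classification of invariant measures is needed. Partial invariance already gives
a lower bound for each type, and these lower bounds add up to the total count, so
each is an equality. A related comparison of the circle method with a mass formula
appears in \cite{ERS}.

\begin{remark}
The argument gives no rate of convergence, and it does not settle the question for
$p\ge7$. It uses a space of first-order operators, of dimension $p$, inside a space
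of skew operators, of dimension $p(p-1)/2$. The former has half the dimension of
the latter only when $p=5$.
\end{remark}

The article is organized as follows. Section~\ref{sec:bundle} constructs
$\mathscr L_f$ and derives \eqref{eq:wronskian}. Section~\ref{sec:sums} converts the
exponential sums into lattice point counts, and Section~\ref{sec:dynamics} proves
the lower bound needed on the minor arcs. Section~\ref{sec:count} treats the major
arcs and proves the two theorems.

\subsection*{Notation and conventions.}
From now on $k=\F_q$ has characteristic $5$. Put $K=k(x)$, $t=x^5$, and $F=k(t)$. A
prime denotes $d/dx$. We identify the places of $K$ and $F$. At a place $v$, the
field $F_v$ has valuation ring $O_v$, uniformizer $\pi_v$, and residue field $k_v$
of order $q_v$. The extension $K_v=K\otimes_FF_v$ is totally ramified, with
valuation ring $\cO_v$ and normalized valuation $\ord_v$. The adele rings are $\A$
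and $\A_K$, and $\widehat\cO=\prod_v\cO_v$. The idele $x_\infty$ is $x$ at $\infty$
and $1$ elsewhere. A \emph{test function} is a locally constant function with
compact support. Compact groups carry their probability Haar measures, except in
integrals over $\A_K$ and its powers. We write $\nu(\phi)$ for $\int\phi\,d\nu$.

\section{The Cartier kernel and a Wronskian equation}\label{sec:bundle}

\subsection{Skew operators}

Define the $F$-linear map $\tau:K\to F$ by $\tau(\sum_{i=0}^4c_ix^i)=c_4$. It kills
derivatives, and $\tau(PQ)$ is a nondegenerate symmetric form on $K$. Let $\fn$ be
the $10$-dimensional space of skew-adjoint $F$-endomorphisms of $K$. We identify it
with $\bigwedge^2_FK$ by
\[
 (P\wedge Q)(b)=\tau(Qb)P-\tau(Pb)Q.
\]
The form $\langle T,Z\rangle=-\frac12\operatorname{tr}(TZ)$ on $\fn$ is
nondegenerate, and $\langle T,P\wedge Q\rangle=\tau(P\cdot TQ)$. The Wronskian
$W(P\wedge Q)=PQ'-P'Q$ is an $F$-linear map $\fn\to K$.

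For $f\in K$, put $\partial_fQ=2fQ'+f'Q$. Since $\tau((fPQ)')=0$, we have
\begin{equation}\label{eq:adjoint}
 \tau(P\,\partial_fQ)=\tau\bigl(f\,W(P\wedge Q)\bigr).
\end{equation}
Thus $\partial_f\in\fn$ and $\langle\partial_f,Z\rangle=\tau(fW(Z))$. Let
$\fw=\{\partial_f:f\in K\}$.

\begin{lemma}\label{lem:witt}
The following hold over $F$ and over every $F_v$.
\begin{enumerate}[(i)]
\item If $f\ne0$, then $\partial_f$ has rank $4$. Its kernel is spanned by $f^2$, and
its image is $\{Q:\tau(Qf^2)=0\}$.
\item We have $\fw=\fw^\perp=\ker W$.
\item Multiplication by $b\in K$ sends the bivector $\partial_f$ to
$b\,\partial_f\,b=\partial_{b^2f}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The identity $\partial_f(f^2c)=2f^3c'$ gives the kernel in (i), and
skew-adjointness gives the image. Part (iii) is a direct expansion.

For (ii), consider $x^l(d/dx)^j$ with $j\le2$ in the basis $1,x,\dots,x^4$. Its trace
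is zero unless $l\equiv j\pmod5$. In that case the trace is a multiple of
$\sum_{i\in\F_5}i(i-1)\cdots(i-j+1)=0$. Each $\partial_f\partial_\theta$ is a linear
combination of such operators, so $\fw\subseteq\fw^\perp$. Both spaces have
dimension $5$, and $\fw^\perp=\ker W$ by \eqref{eq:adjoint}.
\end{proof}

\subsection{Integral structures}

Put $\fn_v^\circ=\bigwedge^2_{O_v}\cO_v$. For $\phi\in K_v$, set
$\iota_v(\phi)=\partial_\phi$ if $v$ is finite, and
$\iota_\infty(\phi)=\partial_{x^{-6}\phi}$. If $v$ is finite and $z$ is a
uniformizer of $K_v$, then $z'$ is a unit and $Q'/Q\equiv(\ord_vQ)z'/z$ modulo
$\cO_v$. Hence, for nonzero $\phi,Q\in K_v$,
\begin{equation}\label{eq:order}
 \ord_v(\partial_\phi Q)=\ord_v\phi+\ord_vQ-1
 \qquad\text{if }\ \ord_v\phi+2\ord_vQ\not\equiv0\pmod5.
\end{equation}

\begin{lemma}\label{lem:integral}
Let $v$ be a place.
\begin{enumerate}[(i)]
\item The map $\iota_v$ identifies $\cO_v$ with $(\fw\otimes F_v)\cap\fn_v^\circ$.
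The image $W(\fn_v^\circ)$ is $\cO_v$ for finite $v$, and $x^{-2}\cO_\infty$ for
$v=\infty$.
\item The $\GL_{O_v}(\cO_v)$-orbit of $\iota_v(\phi)$ depends only on $\ord_v\phi$.
\item If $\ord_v\phi\in\{0,1\}$, then $\iota_v(\phi)$ has rank $4$ modulo $\pi_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $v$ is finite. Then $\cO_v=\bigoplus_{i=0}^4O_vx^i$ is self-dual, so
$\fn_v^\circ$ consists of the skew operators preserving $\cO_v$. Part (i) follows
from $\partial_\phi x-x\partial_\phi1=2\phi$, $W(1\wedge x^j)=jx^{j-1}$, and
$W(x\wedge x^4)=3x^4$.

Every unit $e$ of $\cO_v$ equals $e^5(e^{-2})^2$, with $e^5\in O_v^\times$. The
square factor does not change the orbit, by Lemma~\ref{lem:witt}(iii). Neither does
the scalar factor, by the normal form for alternating matrices over $O_v$. This
proves (ii).

For (iii), apply \eqref{eq:order} to elements $Q$ of orders $1,2,3,4$ if
$\ord_v\phi=0$, and of orders $0,1,3,4$ if $\ord_v\phi=1$. The four images have
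distinct orders less than $5$, so they are independent modulo $\pi_v$.

At infinity, let a superscript $z$ denote the same constructions in the coordinate
$z=1/x$. Then $\tau(P)=\tau^z(z^8P)$ and $W=-z^2W^z$. Substitution in
\eqref{eq:adjoint} shows that the bivector $\partial_f$ equals the bivector
$\partial^z_{-x^6f}$. The assertions follow from those at the place $z=0$.
\end{proof}

\subsection{The symplectic bundle}\label{subsec:bundle}

Put $d=g+4$. For a nonzero $f$ of degree at most $2g+2$,
Lemma~\ref{lem:witt}(iii) gives
\begin{equation}\label{eq:scaled}
 x_\infty^{-d}\,\partial_f\,x_\infty^{-d}=(\iota_v(f_v))_v.
\end{equation}
If $f$ is smooth, let $\mathscr L_f$ be the bundle on the $t$-line $\mathbf P^1$
whose generic fiber is $\im\partial_f$ and whose local lattices are cut out by
$x_\infty^d\widehat\cO$. By \eqref{eq:scaled} and Lemma~\ref{lem:integral}(iii),
$\partial_f$ is an everywhere nondegenerate section of $\bigwedge^2\mathscr L_f$.
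Thus $\mathscr L_f$ is symplectic, and we may speak of its type $\lambda$.

The regular differentials on $X_f$ are $Q\,dx/y$ with $Q\in k[x]$ and
$\deg Q\le g-1$. Since $y^5=yf^2$, the Cartier operator sends $Q\,dx/y$ to
$\tau(Qf^2)^{1/5}dx/y$. By Lemma~\ref{lem:witt}(i), its kernel is
$H^0(\mathscr L_f(-1))$. Therefore
\begin{equation}\label{eq:a}
 a(X_f)=\lambda_1+\lambda_2.
\end{equation}

\begin{remark}
If $Q=\partial_fP$, then $Qf^2=(2Pf^3)'$. It follows that the symplectic form dual to
$\partial_f$ is Raynaud's pairing, in the form given in \cite[\S3.4]{Chi}, up to a
scalar in $F^\times$ and a Frobenius twist.
\end{remark}

\subsection{Frames and masses}

For $\bQ=(Q_1,\dots,Q_4)\in K^4$, put
\[
 \beta(\bQ)=Q_1\wedge Q_2+Q_3\wedge Q_4.
\]
The group $\Sp_4(F)$ acts on $K^4=K\otimes_FF^4$ and preserves $\beta$. Call $\bQ$ a
\emph{frame} if its entries are independent over $F$, or equivalently if
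$\beta(\bQ)$ has rank $4$. The frames over a given bivector of rank $4$ form one free
$\Sp_4(F)$-orbit. The same holds over $F_v$.

Equation \eqref{eq:wronskian} says that $W(\beta(\bQ))=0$. By Lemma~\ref{lem:witt},
each solution either is \emph{degenerate}, meaning that $\beta(\bQ)=0$, or is a frame
with $\beta(\bQ)=\partial_f$ for a unique $f\ne0$.

For $Z\in\fn\otimes F_v$ of rank $4$, let $n_v(Z)$ be the number of
$\Sp_4(O_v)$-orbits of frames in $\cO_v^4$ over $Z$. It is finite by compactness. It
depends only on the elementary divisors of $Z$, and so is locally constant. If $Z$ is
integral and has rank $4$ modulo $\pi_v$, then every such frame is a basis of
$\im Z\cap\cO_v$, and $n_v(Z)=1$. By Lemma~\ref{lem:integral} we may write $n_v(j)$
for $n_v(\iota_v(\phi))$ when $\ord_v\phi=j$. We have $n_v(0)=n_v(1)=1$, and
$n_v(j)=0$ for $j<0$.

Let $\mathcal K=\prod_v\Sp_4(O_v)$. The double cosets
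$\mathcal K\backslash\Sp_4(\A)/\Sp_4(F)$ classify symplectic bundles of rank $4$ on
$\mathbf P^1$. By the splitting theorem for such bundles \cite{Harder68}, they are
represented by the elements $h_\lambda$ equal to
$\operatorname{diag}(t^{\lambda_1},t^{-\lambda_1},t^{\lambda_2},t^{-\lambda_2})$ at
$\infty$ and to $1$ elsewhere. Let $A_\lambda$ be the order of
$\Sp_4(F)\cap h_\lambda^{-1}\mathcal Kh_\lambda$. This group is the product of the
centralizer of $\lambda$ in $\Sp_4(k)$ and a group of order $q^{j+1}$ for each
positive entry $j$ of $(2\lambda_1,2\lambda_2,\lambda_1+\lambda_2,\lambda_1-\lambda_2)$.
In the four cases of \eqref{eq:P}, the number $A_\lambda$ is respectively
\[
 q^4(q^2-1)(q^4-1),\quad q^{4\lambda_1+4}(q-1)(q^2-1),\quad
 q^{6\lambda_1+4}(q-1)(q^2-1),\quad q^{4\lambda_1+2\lambda_2+4}(q-1)^2.
\]
Put $\kappa_v=q_v^{-10}|\Sp_4(k_v)|=(1-q_v^{-2})(1-q_v^{-4})$. The zeta function of
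$\mathbf P^1$ gives $\prod_v\kappa_v=\prod_{i=1}^4(1-q^{-i})$. Hence
\begin{equation}\label{eq:mass}
 \mathsf P_q(\lambda)=\frac{q^{10}}{A_\lambda}\prod_v\kappa_v,
 \qquad \sum_\lambda\mathsf P_q(\lambda)=1.
\end{equation}
For the second identity, put $z=q^{-1}$. The four cases contribute
$(1-z)(1-z^3)$, $z(1-z^3)$, $z^3(1-z^4)/(1+z^3)$, and $z^6(1+z)/(1+z^3)$, whose sum
is $1$.

For a test function $\Phi$ on $\A_K^4$, put $\Phi^{(d)}(\bQ)=\Phi(x_\infty^{-d}\bQ)$
and
\[
 \cN_d(\Phi)=q^{-2d}\sum_{f\in K^\times}\ \sum_{\substack{\bQ\in K^4\\ \beta(\bQ)=\partial_f}}
 \Phi^{(d)}(\bQ).
\]
This is the normalized count of nondegenerate solutions of \eqref{eq:wronskian}. Let
$\Phi_\lambda$ be the indicator function of $h_\lambda^{-1}\widehat\cO^4$.

\begin{prop}\label{prop:frames}
Let $d=g+4$. For $f\in K^\times$, put
$r_\lambda(f)=A_\lambda^{-1}\sum_{\beta(\bQ)=\partial_f}\Phi_\lambda^{(d)}(\bQ)$. This
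is zero unless $f$ is a polynomial of degree at most $2g+2$, in which case
\[
 \sum_\lambda r_\lambda(f)=n(f):=\prod_vn_v(\ord_vf_v).
\]
If $f$ is smooth, then $r_\lambda(f)=1$ for the type $\lambda$ of $\mathscr L_f$, and
$r_\lambda(f)=0$ for all other types.
\end{prop}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:integral}(i). Fix a frame $\bQ_0$
over $\partial_f$. By \eqref{eq:scaled}, $n(f)$ counts the cosets $\mathcal Kh$ in
$\Sp_4(\A)$ with $x_\infty^{-d}h\bQ_0\in\widehat\cO^4$. As $\gamma$ runs over
$\Sp_4(F)$, the coset $\mathcal Kh_\lambda\gamma$ runs $A_\lambda$ times over each
coset in the double coset of $h_\lambda$. This proves the formula. If $f$ is smooth,
then $n(f)=1$. For the unique coset $\mathcal Kh_\lambda\gamma$, the entries of
$h_\lambda\gamma\bQ_0$ form a basis of $\mathscr L_f$ at every place, so
$\mathscr L_f$ has type $\lambda$.
\end{proof}

\section{Exponential sums as lattice point counts}\label{sec:sums}

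\subsection{Poisson summation}

Let $\psi$ be the character of $\A/F$ attached to $dt$. Under the pairing
$\psi(\tau(PQ))$ on $\A_K$, the annihilator of $K$ is $K$, and that of $\widehat\cO$
is $x_\infty^{-2}\widehat\cO$. We use the self-dual measure, for which $\A_K/K$ has
volume $1$ and $\widehat\cO$ has volume $q$. For $T\in\fn\otimes\A$, put
\[
 E_d(T)=q^{-2d}\sum_{\bQ\in K^4}\Phi^{(d)}(\bQ)\,\psi(\langle T,\beta(\bQ)\rangle).
\]

Give $V=K\oplus K$ the split quadratic form $(P,Q)\mapsto\tau(PQ)$ over $F$. We use
the isometries
\[
 u(T)=\begin{pmatrix}1&T\\0&1\end{pmatrix},\qquad
 u^-(Y)=\begin{pmatrix}1&0\\Y&1\end{pmatrix},\qquad
 \ell(B)=\begin{pmatrix}B&0\\0&(B^*)^{-1}\end{pmatrix},
\]
where $T,Y$ are skew and $B^*$ is the adjoint of $B$. Let $\Delta=\ell(t^2)$, acting
at infinity only, so that $\Delta u(T)\Delta^{-1}=u(t^4T)$ there. Define a test
function on $(V\otimes\A)^2$ by
\[
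 \widehat\Phi\bigl((P_1,Q_1),(P_3,Q_3)\bigr)
 =\int_{\A_K^2}\Phi(\bQ)\,\psi\bigl(-\tau(P_1Q_2+P_3Q_4)\bigr)\,dQ_2\,dQ_4.
\]
For $d=10m$, Poisson summation in $Q_2$ and $Q_4$ gives
\begin{equation}\label{eq:poisson}
 E_d(T)=\sum_{\bv\in V^2}\widehat\Phi(\Delta^mu(T)\bv).
\end{equation}

Put $V_\infty=V\otimes F_\infty$, and let $G$ be the kernel of the spinor norm on
$\SO(V_\infty)$. It is open, has finite index, and contains $\Delta$ and all $u(T)$
and $u^-(Y)$. Let $V_0=k[x]\oplus k[x]$. Choose a nonzero $M\in k[t]$ such that
$\widehat\Phi$ is invariant under the isometries of $\prod_{v\ne\infty}V_0\otimes O_v$
that are congruent to $1$ modulo $M$. Let $\Gamma\subset G$ consist of the isometries
of $V_0$ in $G$ that are congruent to $1$ modulo $M$, and put $\cX=G/\Gamma$. We use
three standard facts.
\begin{enumerate}[(a)]
\item The space $\cX$ has a $G$-invariant probability measure $\sigma$
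\cite{Harder69}.
\item A closed subset of $\cX$ is compact exactly when the nonzero vectors of its
lattices $hV_0$ are bounded away from $0$. This is Mahler's criterion.
\item The action of $\Delta$ on $(\cX,\sigma)$ is mixing \cite{HoweMoore}.
\end{enumerate}

Letting $h\in G$ act at infinity, define a function on $\cX$ by
\[
 \Theta(h\Gamma)=\sum_{\bv\in V^2}\widehat\Phi(h\bv).
\]
It is invariant under an open subgroup of $G$. Let $\nu_m$ be the image of Haar measure
on $K_\infty/Mk[x]$ under $\theta\mapsto\Delta^mu(\partial_\theta)\Gamma$. Define
$\nu_m^{\fn}$ in the same way, with all of $\fn$ in place of $\fw$.

Every class in $\A_K/K$ has a representative $\theta$ whose finite part is divisible
by $M$, and $\theta_\infty$ is then well defined modulo $Mk[x]$. By
\eqref{eq:poisson}, the function $E_d(\partial_\theta)$ on $\A_K/K$ is the pullback of
$\Theta$ under a map that carries Haar measure to $\nu_m$. The same applies to $\fn$.
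Orthogonality of characters therefore gives, for $d=10m$,
\begin{equation}\label{eq:circle}
 \nu_m^{\fn}(\Theta)=q^{-2d}\sum_{\beta(\bQ)=0}\Phi^{(d)}(\bQ),\qquad
 \int_{\A_K/K}E_d(\partial_\theta)\,d\theta=\cN_d(\Phi)+\nu_m^{\fn}(\Theta).
\end{equation}

\subsection{Degenerate solutions}

The next lemma is Margulis's thickening argument; compare \cite{EskinMcMullen}.

\begin{lemma}\label{lem:horosphere}
Let $\fn_0$ be a compact open subgroup of $\fn\otimes F_\infty$, and let
$\phi\in L^1(\sigma)$ be invariant under an open subgroup of $G$. Then
$\int_{\fn_0}\phi(\Delta^mu(T)y)\,dT\to\sigma(\phi)$ as $m\to\infty$, uniformly for
$y$ in compact sets.
\end{lemma}

\begin{proof}
Choose a small congruence subgroup $H\subset G$ that fixes $\phi$ and factors as
$H=H^-H^+$, where $H^+\subseteq u(\fn_0)$ and $H^-$ is block lower triangular.
Splitting $\fn_0$ into cosets, we may assume that $u(\fn_0)=H^+$. Since
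$\Delta^mH^-\Delta^{-m}\subseteq H$, the integral is the $\sigma$-average of
$\phi\circ\Delta^m$ over the open set $Hy$. It tends to $\sigma(\phi)$ by mixing and
approximation in $L^1$. A compact set meets only finitely many $H$-orbits.
\end{proof}

\begin{lemma}\label{lem:degenerate}
If $\widehat\Phi\ge0$, then $\sigma(\Theta)<\infty$ and
$\nu_m^{\fn}(\Theta)\to\sigma(\Theta)$.
\end{lemma}

\begin{proof}
We first show that $\nu_m^{\fn}(\Theta)$ is bounded. After clearing denominators in
\eqref{eq:circle}, it suffices to show that there are $O(q^{2d})$ degenerate
$\bQ\in k[x]^4$ of degree at most $d$. Write $\bQ=\sum_{j=0}^4x^j\mathbf c_j$, where
$\mathbf c_j\in k[t]^4$ has degree at most $s=\lfloor d/5\rfloor$. The condition
$\beta(\bQ)=0$ says that the $\mathbf c_j$ span an isotropic subspace of $F^4$.

There are $O(q^{4e})$ lines of height $e$ in $F^4$, and each contains at most
$q^{s+1-e}$ nonzero polynomial vectors of degree at most $s$. Lines thus contribute
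$O(q^{5s})$. There are also $O(q^{4e})$ isotropic planes of height $e$, since the
Pl\"ucker coordinates $p_{13},p_{14},p_{23},p_{24}$ determine $p_{12}=-p_{34}$ up to
sign. If such a plane is spanned by vectors of degree at most $s$, a reduced basis
shows that it contains exactly $q^{2s+2-e}$ of them. Planes thus contribute
$O(\sum_eq^{4e}q^{5(2s-e)})=O(q^{2d})$.

Lemma~\ref{lem:horosphere}, applied to test functions $0\le\phi\le\Theta$, now gives
$\sigma(\Theta)<\infty$. We may then apply it to $\Theta$ itself.
\end{proof}

\subsection{Nonescape of mass}

Put $V_+=K_\infty\oplus0$, and let $\mathcal R\subset\cX$ be the set of $h\Gamma$ such
that $hV_0$ contains a nonzero vector of $V_+$.

\begin{lemma}\label{lem:tight}
Let $\nu$ be a weak limit of a subsequence of $(\nu_m)$. Then $\nu$ is a probability
measure invariant under $u(\fw\otimes F_\infty)$, and $\nu(\mathcal R)=0$. For every
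$\varepsilon>0$ there is a compact $\Omega\subset\cX$ with
$\nu(\Delta^j\Omega)\ge1-\varepsilon$ for all $j\ge0$.
\end{lemma}

\begin{proof}
Let $\alpha(h\Gamma)$ be the number of vectors of $hV_0$ in
$x^{-2}\cO_\infty\oplus\cO_\infty$. This function is locally constant, and it is proper
by Mahler's criterion. The calculation leading to \eqref{eq:circle}, with one pair of
variables, shows that $\nu_m(\alpha)$ is a constant times
\[
 q^{-d}\,\#\{(Q_1,Q_2)\in k[x]^2:\deg Q_i\le d,\ W(Q_1\wedge Q_2)=0\}.
\]
Such a pair has the form $(c_1Q_0,c_2Q_0)$ with $c_i\in k[t]$ and $Q_0\in k[x]$. The
number of pairs is $O(\sum_{e\le d}q^eq^{2(d-e)/5})=O(q^d)$. Hence
$\nu_m(\alpha)\le C$ for a constant $C$, and $\nu$ is a probability measure. It is
invariant because every $\nu_m$ is.

Since $\Delta^{-j}\nu_m=\nu_{m-j}$, we also have
$\int\alpha(\Delta^{-j}y)\,d\nu(y)\le C$ for all $j\ge0$. We may therefore take
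$\Omega=\{\alpha\le C/\varepsilon\}$. On $\mathcal R$ we have
$\alpha(\Delta^{-j}y)\to\infty$, so $\nu(\mathcal R)=0$ by Fatou's lemma.
\end{proof}

\section{Unipotent invariance and the minor arcs}\label{sec:dynamics}

In this section we put $\bF=F_\infty$ and $\bK=K_\infty$, and write $\fn,\fw$ for the
completions at infinity. For a compact subgroup $B\subset\fn$, let $\Av_B$ denote
averaging over $u(B)$. Our aim is the following inequality.

\begin{prop}\label{prop:lower}
If $\widehat\Phi\ge0$, then every weak limit $\nu$ of a subsequence of $(\nu_m)$
satisfies $\nu(\Theta)\ge\sigma(\Theta)$.
\end{prop}

\subsection{Subspaces containing $\fw$}

Let $\fu$ be an $\bF$-subspace with $\fw\subseteq\fu\subseteq\fn$. Then
$\fu^\perp\subseteq\fw$, so every nonzero element of $\fu^\perp$ has rank $4$. We need
one fact for large codimension and one for small codimension.

\begin{lemma}\label{lem:curved}
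Suppose that $\fu$ has codimension at least $4$. If $Y\in\fn$ and $TYT\in\fu$ for all
$T\in\fu$, then $Y=0$.
\end{lemma}

\begin{proof}
For $T\in\fn$, let $\Pf_T$ be the linear form on $\bigwedge^4\bK$ that sends
$P_1\wedge\dots\wedge P_4$ to the Pfaffian of $(\tau(P_i\cdot TP_j))$. We have
$T(P\wedge Q)T=-TP\wedge TQ$. Expanding on decomposable $Y$ and $Z$ gives
\[
 \langle TYT,Z\rangle=\Pf_T(Y\wedge Z)-\langle T,Y\rangle\langle T,Z\rangle.
\]
Take $T=\partial_\theta\ne0$ and $Z\in\fu^\perp$. Then $\Pf_T(Y\wedge Z)=0$. As $T$ has
rank $4$ and kernel $\bF\theta^2$, this means that $Y\wedge Z\wedge\theta^2=0$. The
squares span $\bK$, so $Y\wedge Z=0$.

Write $Z=\partial_f\ne0$, and write $Y=Y_0+e\wedge P$ with $e\notin\im Z$,
$P\in\im Z$, and $Y_0\in\bigwedge^2\im Z$. Then $P\wedge Z=0$, which forces $P=0$.
Thus $Y\in\bigwedge^2\im\partial_f$, and so $Y(f^2)=0$. This holds for all $f$ in a
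subspace $U\subseteq\bK$ of dimension at least $4$. By polarization, $Y$ kills $f_0U$
for any $f_0\in U$. Hence $Y$ has rank at most $1$, and being skew it is zero.
\end{proof}

For $\bw=(w_1,w_2)\in\bK^2$, put $\fu\bw=\{(Tw_1,Tw_2):T\in\fu\}$.

\begin{lemma}\label{lem:transitive}
Suppose that $\fu$ has codimension at most $3$. There is a proper Zariski closed subset
$\mathcal Z\subset\bK^2$ such that $\fu\bw=\fn\bw$ whenever $\bw\notin\mathcal Z$. The
same equality holds whenever $w_1,w_2$ are linearly dependent.
\end{lemma}

\begin{proof}
The orthogonal complement of $\{T\in\fn:Tw_1=Tw_2=0\}$ is
$\bK\wedge w_1+\bK\wedge w_2$. Thus $\fu\bw\ne\fn\bw$ exactly when this space contains
a nonzero $Z\in\fu^\perp$. Such a $Z$ has rank $4$, so $w_1,w_2$ must be independent
and span a Lagrangian plane in $\im Z$. These planes form a family of dimension $3$
for each point of $\mathbf P(\fu^\perp)$ of rank $4$. They therefore lie in a
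subvariety of dimension at most $5$ of the $6$-dimensional Grassmannian of planes in
$\bK$.
\end{proof}

\subsection{Additional invariance}

\begin{prop}\label{prop:drift}
Let $\mu$ be an ergodic $u(\fw)$-invariant probability measure on $\cX$ with
$\mu(\mathcal R)=0$. Then $\mu$ is invariant under $u(\fu)$ for a subspace
$\fu\supseteq\fw$ of codimension at most $3$ in $\fn$.
\end{prop}

\begin{proof}
Let $\mathfrak h$ be the additive group of $T\in\fn$ such that $u(T)$ preserves $\mu$,
and let $\fu$ be the largest $\bF$-subspace of $\mathfrak h$. Suppose that $\fu$ has
codimension at least $4$. Write $\fn=\fu\oplus\fc$, let $\pr$ be the projection to
$\fc$, and use the sup norm for a basis adapted to this decomposition, with $|t|=q$.
Let $B(r)$ be the ball of radius $r$ about $0$ in $\fu$.

The balls are compact subgroups, and $\mu$ is ergodic for $u(\fu)$. By the reverse
martingale theorem, $\Av_{B(r)}\phi\to\mu(\phi)$ almost everywhere for each
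$\phi\in L^1(\mu)$. Call a point \emph{generic} if this holds there for all test
functions. Almost every point is generic. Since $\fn$ is abelian, if $y$ and $u(T)y$
are both generic, then $T\in\mathfrak h$. Choose a compact set $\Omega_1$ of generic
points with $\mu(\Omega_1)>9/10$. Then choose $r_0$ and a compact set $\Omega_0$ of
positive measure on which
\begin{equation}\label{eq:density}
 \Av_{B(r)}\mathbf1_{\Omega_1}\ge9/10\qquad\text{for all }r\ge r_0.
\end{equation}

\emph{Step 1: there are $h_i\to1$ in $G$, with $h_iV_+\ne V_+$, and points
$y_i\in\Omega_0$ with $h_iy_i\in\Omega_0$.} Suppose not. By Poincar\'e recurrence, we
can choose $y=h\Gamma\in\Omega_0\setminus\mathcal R$ with the following property for
both $T=\partial_1$ and $T=\partial_x$: there are $s_i\in\bF$ with $|s_i|\to\infty$,
and $p_i\to1$ in $G$, such that $u(s_iT)y=p_iy\in\Omega_0$. By assumption, $p_i$
preserves $V_+$ for large $i$.

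Let $\mathcal A$ be the algebra of $F$-endomorphisms of $V$ whose extensions to
$V_\infty$ preserve $h^{-1}V_+$. It contains the elements
$\gamma_i=h^{-1}p_i^{-1}u(s_iT)h$ of $\Gamma$. Hence $\mathcal A\otimes\bF$ contains
\[
 \lim_is_i^{-1}\gamma_i=h^{-1}(u(T)-1)h.
\]
This element kills $h^{-1}V_+$ and has image in $h^{-1}V_+$. The elements of
$\mathcal A\otimes\bF$ with these two properties form an ideal of square zero, so they
lie in the radical. Since $\bF/F$ is separable, this radical is
$(\operatorname{rad}\mathcal A)\otimes\bF$ \cite[\S12]{Bourbaki}. The nilpotent ideal
$\operatorname{rad}\mathcal A$ kills some nonzero $e\in V_0$. Writing $he=(P,Q)$, we
obtain $\partial_1Q=\partial_xQ=0$. The two kernels are $\bF$ and $\bF x^2$, so $Q=0$.
Thus $y\in\mathcal R$, a contradiction.

\emph{Step 2: the two orbits diverge along a quadratic polynomial.} Write
$h_i=u^-(Y_i)\ell(B_i^{-1})u(Z_i)$, where $Y_i,Z_i\to0$, $B_i\to1$, and $Y_i\ne0$.
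When $|T||Y_i|$ is small, block multiplication gives
\begin{equation}\label{eq:shear}
 u(T)h_i=\epsilon_i(T)\,u(\varphi_i(T)),\qquad
 \varphi_i(T)=B_i(1+TY_i)^{-1}TB_i^*+Z_i,
\end{equation}
where
\[
 \epsilon_i(T)=\begin{pmatrix}1+TY_i&0\\Y_i&(1+Y_iT)^{-1}\end{pmatrix}\ell(B_i^{-1}).
\]
For $T\in\fu$, we have
\[
 \pr\varphi_i(T)=\pr Z_i+L_i(T)+R_i(T)+O(|T|^3|Y_i|^2),
\]
with $L_i(T)=\pr(B_iTB_i^*)$ and $R_i(T)=-\pr(B_iTY_iTB_i^*)$. Measure these linear and
quadratic maps on $\fu$ by the largest size of a coefficient. Then $\|L_i\|\to0$.
Lemma~\ref{lem:curved} and $B_i\to1$ give $\|R_i\|\asymp|Y_i|$. Choose $s_i\in\bF$ with
\[
 1\le\max\{|s_i|\,\|L_i\|,\ |s_i|^2\|R_i\|\}\le q^2.
\]
Then $|s_i|\to\infty$ and $|s_i|^2|Y_i|=O(1)$. After passing to a subsequence,
$\pr\varphi_i(s_iT)$ converges to $\chi(T)=L(T)+R(T)$ for all $T\in\fu$. Here
$L:\fu\to\fc$ is linear, $R:\fu\to\fc$ is homogeneous quadratic, and they are not both
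zero. Also $\epsilon_i(s_iT)\to1$.

\emph{Step 3: the values of $\chi$ preserve $\mu$.} Fix $r$, and put
$\varphi_i^{\fu}=\varphi_i-\pr\varphi_i$. On the ball $s_iB(r)$, the map
$\varphi_i^{\fu}(T)-T$ has Lipschitz constant tending to $0$, and its value at $0$ tends
to $0$. For large $i$, the map $\varphi_i^{\fu}$ is therefore an isometry of this ball
onto itself, and it preserves Haar measure. By \eqref{eq:density}, the set $\Sigma_i$
of $T\in B(r)$ for which both
\[
 u(s_iT)h_iy_i\quad\text{and}\quad u(\varphi_i^{\fu}(s_iT))y_i
\]
lie in $\Omega_1$ has relative measure at least $4/5$. So does
$\Sigma=\limsup_i\Sigma_i$. If $T\in\Sigma$, then \eqref{eq:shear} and compactness give
a point $y\in\Omega_1$ with $u(\chi(T))y\in\Omega_1$. Hence $\chi(T)\in\mathfrak h$.

For any $T\in B(r)$, there is $E\in B(r)$ such that $T+E$, $T+2E$, and $T+3E$ lie in
$\Sigma$, because each condition fails on a set of relative measure at most $1/5$. As
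$\chi$ has degree at most $2$,
\[
 \chi(T)=3\chi(T+E)-3\chi(T+2E)+\chi(T+3E)\in\mathfrak h.
\]
Since $r$ was arbitrary, $\chi(\fu)\subseteq\mathfrak h$. Comparing $T$ with $-T$ shows
that $\mathfrak h$ contains all values of $L$ and of $R$. For $s\in\bF$, it then
contains $sL(T)=L(sT)$ and $2sR(T)=R(sT+T)-R(sT)-R(T)$. Thus $\mathfrak h$ contains a
line in $\fc$, contrary to the maximality of $\fu$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Decompose $\nu$ into ergodic components for $u(\fw)$. By Lemma~\ref{lem:tight}, almost
every component $\mu$ satisfies $\mu(\mathcal R)=0$. Fix such a $\mu$, take $\fu$ from
Proposition~\ref{prop:drift}, and take $\mathcal Z$ from Lemma~\ref{lem:transitive}.

For $\bv\in(V\otimes\A)^2$, let $\bw(\bv)\in\bK^2$ be the pair of second coordinates at
infinity. It is unchanged by $u(\fn)$. Say that $\bv\in V^2$ is \emph{retained} at
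$h\in G$ if its two vectors are dependent over $F$, or if $\bw(h\bv)\notin\mathcal Z$.
In either case $\fu\bw(h\bv)=\fn\bw(h\bv)$. For a nonnegative Borel function $\Xi$ with
the same invariance at the finite places as $\widehat\Phi$, put
\[
 \Theta^\circ_\Xi(h\Gamma)=\sum_{\bv\text{ retained at }h}\Xi(h\bv),
 \qquad J(\Xi)=\mu(\Theta^\circ_\Xi)\in[0,\infty].
\]
Write $\Theta^\circ=\Theta^\circ_{\widehat\Phi}$. It is lower semicontinuous and at most
$\Theta$. If the vectors of $\bv$ are independent, some $h\in\SO(V_\infty)$ makes the
entries of $\bw(h\bv)$ independent, and some $\ell(B)$ then moves this pair outside
$\mathcal Z$. So $\bv$ is retained outside a proper Zariski closed subset of
$\SO(V_\infty)$. It follows that $\sigma(\Theta^\circ)=\sigma(\Theta)$.

We claim that
\begin{equation}\label{eq:average}
 \mu(\Theta^\circ)=\mu(\Av_{\fn_0}\Theta^\circ)
\end{equation}
for every compact open subgroup $\fn_0\subset\fn$. Let $B(r)$ again denote the balls in
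$\fu$. Invariance of $\mu$ and Tonelli's theorem give $J(\Av_{B(r)}\Xi)=J(\Xi)$. Let
$\xi_r$ be the indicator function of the condition $\fn_0\bw(\bv)\subseteq B(r)\bw(\bv)$.
Where it holds, $\bv$ has the same orbit under $u(B(r))$ as under $u(B(r)+\fn_0)$. Thus
$\xi_r\widehat\Phi$ and $\xi_r\Av_{\fn_0}\widehat\Phi$ have the same average over
$u(B(r))$, and $J$ takes the same value on them. As $r\to\infty$, the function $\xi_r$
increases to $1$ wherever $\fu\bw(\bv)=\fn\bw(\bv)$. Monotone convergence proves
\eqref{eq:average}.

Now fix $\fn_0$, a compact $\Omega\subset\cX$, and a test function
$0\le\phi\le\Theta^\circ$. Apply \eqref{eq:average} to $t^{4j}\fn_0$. By
Lemma~\ref{lem:horosphere}, $\Av_{t^{4j}\fn_0}\phi=\sigma(\phi)+o(1)$ uniformly on
$\Delta^j\Omega$ as $j\to\infty$. Hence
$\mu(\Theta)\ge\sigma(\phi)\limsup_j\mu(\Delta^j\Omega)$. Taking the supremum over $\phi$
and using lower semicontinuity, we obtain
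\[
 \mu(\Theta)\ge\sigma(\Theta)\limsup_j\mu(\Delta^j\Omega).
\]
Integrate this over the components. The reverse Fatou inequality gives
$\nu(\Theta)\ge\sigma(\Theta)\limsup_j\nu(\Delta^j\Omega)$, and Lemma~\ref{lem:tight}
completes the proof.
\end{proof}

\section{The distribution of splitting types}\label{sec:count}

\subsection{Local densities}

For a test function $\Phi$ on $\A_K^4$, define
\[
 I_\Phi(\xi)=\int_{\A_K^4}\Phi(\bQ)\,\psi(\langle\partial_\xi,\beta(\bQ)\rangle)\,d\bQ,
 \qquad \fS(\Phi)=\int_{\A_K}I_\Phi(\xi)\,d\xi.
\]
For a test function $\Phi_v$ supported on $\cO_v^4$, put
\[
 \fS_v(\Phi_v)=\lim_{j\to\infty}q_v^{5j}\int_{\cO_v^4}\Phi_v(\bQ)\,
 \mathbf1\bigl[W(\beta(\bQ))\in\pi_v^jW(\fn_v^\circ)\bigr]\,d\bQ,
\]
and write $\fS_v$ for $\fS_v(\mathbf1_{\cO_v^4})$.

\begin{lemma}\label{lem:series}
The function $I_\Phi$ is integrable, the local limits exist, and $\fS_v=1+O(q_v^{-2})$.
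The functional $\fS$ is invariant under $\Sp_4(\A)$. If $\Phi=\prod_v\Phi_v$ with each
$\Phi_v$ supported on $\cO_v^4$, then $\fS(\Phi)=q^5\prod_v\fS_v(\Phi_v)$.
\end{lemma}

\begin{proof}
We may assume that $\Phi$ is a product, so that $I_\Phi$ is a product of local integrals
$I_v$. Let $v$ be finite and $\Phi_v=\mathbf1_{\cO_v^4}$. Integration in $Q_1$ and $Q_3$
shows that $I_v(\xi)$ is the inverse square of the order of the image of
$\partial_\xi:\cO_v\to K_v/\cO_v$. In particular, $I_v=1$ on $\cO_v$. If
$\ord_v\xi=-e<0$, then \eqref{eq:order} shows that this image has order at least
$q_v^{b(e)}$, where
\[
 b(e)=\#\{0\le j\le e:2j\not\equiv e\pmod5\}.
\]
We have $b(1)=b(2)=2$, $b(3)=4$, and $b(e)\ge4e/5$ for all $e$. Hence
\[
 \int_{K_v\setminus\cO_v}|I_v|\le\sum_{e\ge1}q_v^{e-2b(e)}=O(q_v^{-2}).
\]

A general $\Phi_v$ is a linear combination of indicator functions of cosets of
$(\pi_v^j\cO_v)^4$, for some $j$. For such a coset, integration in $Q_1,Q_3$ restricts
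$Q_2,Q_4$ to the empty set or to a coset of the subgroup that occurs for
$(\pi_v^j\cO_v)^4$ itself. So $|I_v(\xi)|$ is at most a constant times the preceding
function evaluated at $\pi_v^{2j}\xi$. The coordinate $1/x$ gives the same bound at
infinity. This proves integrability.

Integrating over the annihilator of $\prod_v\pi_v^{j_v}W(\fn_v^\circ)$ and letting the
$j_v$ grow gives the local limits and the product formula. The factor $q^5$ arises
because $\widehat\cO^4$ has volume $q^4$ and $\prod_vW(\fn_v^\circ)$ has volume $q^{-1}$.
Finally, $\Sp_4(\A)$ preserves both $\beta$ and $d\bQ$.
\end{proof}

Choose a decomposition $\fn_v^\circ=\iota_v(\cO_v)\oplus\fc_v$ of $O_v$-modules. For a
compact open $C\subseteq\cO_v$, let $\Phi_{v,C}$ be the indicator function of the set of
$\bQ\in\cO_v^4$ with $\beta(\bQ)\in\iota_v(C)+\fc_v$. Put
$\delta_v=\int_{\cO_v}n_v(\ord_v\phi)\,d\phi$.

\begin{lemma}\label{lem:local}
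We have $\fS_v\ge\kappa_v\delta_v$ and
\begin{equation}\label{eq:tail}
 \sum_{j\ge2}n_v(j)q_v^{-j}=O(q_v^{-2}).
\end{equation}
If $\ord_v\le1$ on $C$, then $\fS_v(\Phi_{v,C})=\kappa_v\vol(C)$.
\end{lemma}

\begin{proof}
The frames in $K_v^4$ have full measure and form a homogeneous space for $\GL_5(F_v)$.
This space has two natural measures. One is $d\bQ$. The other is obtained by integrating
Haar measure on $\Sp_4(F_v)$, with $\Sp_4(O_v)$ of volume $1$, along the fibers of
$\beta$ against the measure $dZ$ on $\fn\otimes F_v$. Both are multiplied by $|\det|^4$
under $\GL_5(F_v)$, so they are proportional. Comparing them on the integral frames that
stay independent modulo $\pi_v$ gives the constant $q_v^{-10}|\Sp_4(k_v)|=\kappa_v$.
Thus $\beta$ carries the probability measure on $\cO_v^4$ to $\kappa_vn_v(Z)\,dZ$.

The map $W$ identifies $\fc_v$ with $W(\fn_v^\circ)$. It follows that
\[
 \fS_v(\Phi_{v,C})=\lim_{j\to\infty}\kappa_v\int_C\int_{\fc_v}
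 n_v\bigl(\iota_v(\phi)+\pi_v^jE\bigr)\,dE\,d\phi.
\]
If $\ord_v\le1$ on $C$, the integrand is $1$ for $j\ge1$. For $C=\cO_v$, Fatou's lemma
and the local constancy of $n_v$ give $\fS_v\ge\kappa_v\delta_v$. Hence
$\delta_v\le1+O(q_v^{-2})$. Since
$\delta_v=1-q_v^{-2}+(1-q_v^{-1})\sum_{j\ge2}n_v(j)q_v^{-j}$, this proves
\eqref{eq:tail}.
\end{proof}

\subsection{Counting nondegenerate solutions}

\begin{prop}\label{prop:liminf}
If $\widehat\Phi\ge0$, then $\liminf_{d\to\infty}\cN_d(\Phi)\ge\fS(\Phi)$.
\end{prop}

\begin{proof}
Replacing $\Phi$ by $\Phi^{(d_0)}$ preserves the hypothesis and multiplies $\fS(\Phi)$ by
$q^{2d_0}$. We may therefore restrict to $d=10m$. Pass to a subsequence along which
$\cN_d(\Phi)$ tends to its lower limit and $\nu_m$ tends to a measure $\nu$.

Fix a compact open subgroup $\Lambda\subset\A_K$. For large $d$, the group
$\mathfrak M_d=x_\infty^{-2d}\Lambda$ injects into $\A_K/K$, and it has volume
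$q^{-2d}\vol(\Lambda)$. These are the major arcs. As $\xi$ ranges over $\Lambda$, there
are only finitely many functions
$\Psi_\xi(\bQ)=\Phi(\bQ)\psi(\langle\partial_\xi,\beta(\bQ)\rangle)$. By
Lemma~\ref{lem:witt}(iii) and Poisson summation, for large $d$ we have
\[
 E_d(\partial_{x_\infty^{-2d}\xi})=q^{-2d}\sum_{\bQ\in K^4}\Psi_\xi^{(d)}(\bQ)
 =q^{2d}I_\Phi(\xi)\qquad(\xi\in\Lambda).
\]
The major arcs thus contribute $\int_\Lambda I_\Phi$ to the integral in
\eqref{eq:circle}.

Let $0\le\phi\le\Theta$ be a test function on $\cX$. The complement of $\mathfrak M_d$
contributes at least $\nu_m(\phi)-\vol(\mathfrak M_d)\sup\phi$, which tends to
$\nu(\phi)$. Equation \eqref{eq:circle} and Lemma~\ref{lem:degenerate} give
\[
 \lim\cN_d(\Phi)\ge\int_\Lambda I_\Phi+\nu(\phi)-\sigma(\Theta).
\]
Let $\Lambda$ increase to $\A_K$ and $\phi$ increase to $\Theta$, and apply
Proposition~\ref{prop:lower}.
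\end{proof}

The mass formula turns this inequality into an equality.

\begin{theorem}\label{thm:count}
For every test function $\Phi$ on $\A_K^4$, we have
$\lim_{d\to\infty}\cN_d(\Phi)=\fS(\Phi)$.
\end{theorem}

\begin{proof}
We first compute the total count. Define a multiplicative function $n'$ on effective
divisors by $n_v'(j)=n_v(j)-n_v(j-1)$. Then $n_v'(1)=0$, and
$\sum_{\mathfrak d}|n'(\mathfrak d)|q^{-\deg\mathfrak d}$ converges by \eqref{eq:tail}.
We have $n(f)=\sum_{\mathfrak d}n'(\mathfrak d)$, where $\mathfrak d$ runs over the
effective divisors contained in $\sum_v(\ord_vf_v)v$. A given $\mathfrak d$ occurs for
$\max\{q^{2g+3-\deg\mathfrak d}-1,0\}$ nonzero polynomials $f$. By dominated
convergence, $q^{-2g-3}\sum_fn(f)\to\prod_v\delta_v$. Proposition~\ref{prop:frames}
therefore gives
\begin{equation}\label{eq:total}
 \sum_\lambda\frac{\cN_d(\Phi_\lambda)}{A_\lambda}\longrightarrow
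 \mathsf T:=q^{-5}\prod_v\delta_v.
\end{equation}

Each $\Phi_\lambda$ is the indicator function of a product of four compact open
subgroups, so $\widehat\Phi_\lambda\ge0$. Proposition~\ref{prop:liminf},
Lemmas~\ref{lem:series} and~\ref{lem:local}, and \eqref{eq:mass} give
\[
 \liminf_d\frac{\cN_d(\Phi_\lambda)}{A_\lambda}\ge\frac{\fS(\Phi_\lambda)}{A_\lambda}
 \ge\frac{q^5}{A_\lambda}\prod_v\kappa_v\delta_v=\mathsf P_q(\lambda)\mathsf T.
\]
The right-hand sides have sum $\mathsf T$, and the terms in \eqref{eq:total} are
nonnegative. Subtracting the lower bounds for all other types from \eqref{eq:total}
gives $\limsup_d\cN_d(\Phi_\lambda)/A_\lambda\le\mathsf P_q(\lambda)\mathsf T$. This
proves the theorem for $\Phi_\lambda$.

Both $\cN_d$ and $\fS$ are invariant under $\Sp_4(F)$. The theorem thus holds for the
indicator function $\Phi_h$ of $h^{-1}\widehat\cO^4$, for every $h\in\Sp_4(\A)$. Take
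$h=\operatorname{diag}(c,c^{-1},c,c^{-1})$ with $c\in\A^\times$. Then $\widehat\Phi_h$ is
a positive multiple of the indicator function of
$c^{-1}(x_\infty^{-2}\widehat\cO\oplus\widehat\cO)^2$, and $c$ can be chosen so that this
set contains any given compact set.

For general $\Phi$, we may assume by linearity that $\widehat\Phi$ is real. Choose $h$ as
above and $C>0$ with $C\widehat\Phi_h\pm\widehat\Phi\ge0$. Proposition~\ref{prop:liminf},
applied to $C\Phi_h\pm\Phi$, gives $\liminf_d(\pm\cN_d(\Phi))\ge\pm\fS(\Phi)$ for both
signs.
\end{proof}

\subsection{Smooth curves}

\begin{proof}[Proof of Theorem~\ref{thm:types}]
Let $S$ be a finite set of places containing those at which $C_v$ is not the whole set
$\{\phi\in\cO_v:\ord_v\phi\le1\}$. Put
\[
 \Phi_S=\prod_{v\in S}\Phi_{v,C_v}\prod_{v\notin S}\mathbf1_{\cO_v^4}.
\]
Apply Theorem~\ref{thm:count} to $\Phi_S(h_\lambda\bQ)$, with $d=g+4$. By
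\eqref{eq:scaled}, \eqref{eq:mass}, and Lemmas~\ref{lem:series} and~\ref{lem:local},
\begin{equation}\label{eq:sieve}
 q^{-2g-3}\sum_{\substack{f\ne0\\ f_v\in C_v\ (v\in S)}}r_\lambda(f)\longrightarrow
 \mathsf P_q(\lambda)\prod_{v\in S}\vol(C_v)\prod_{v\notin S}\frac{\fS_v}{\kappa_v}.
\end{equation}
By Proposition~\ref{prop:frames}, the smooth $f$ in this sum contribute exactly the number
that we want.

For any other $f$ in the sum, let $\mathfrak d$ be the part of $\sum_v(\ord_vf_v)v$ with
multiplicities at least $2$. It is nonzero and supported outside $S$. We have
$r_\lambda(f)\le n(f)$, and $n(f)$ depends only on $\mathfrak d$. At most
$q^{2g+3-\deg\mathfrak d}$ polynomials have a given $\mathfrak d$. These $f$ therefore
contribute at most
\[
 \prod_{v\notin S}\Bigl(1+\sum_{j\ge2}n_v(j)q_v^{-j}\Bigr)-1
\]
to the left side of \eqref{eq:sieve}, for every $g$. As $S$ increases, this bound tends to
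$0$ by \eqref{eq:tail}, and the last product in \eqref{eq:sieve} tends to $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $C_\infty=1+x^{-1}\cO_\infty$ if $D=2g+2$, and $C_\infty=x^{-1}+x^{-2}\cO_\infty$ if
$D=2g+1$. At the finite places take the whole set. These conditions select the monic
squarefree polynomials of degree $D$, and $q^{2g+3}\prod_v\vol(C_v)=q^D-q^{D-1}$ is their
number. Theorem~\ref{thm:types} and \eqref{eq:a} give
\[
 \lim_{D\to\infty}\rho_{q,D}(a)=\sum_{\lambda_1+\lambda_2=a}\mathsf P_q(\lambda).
\]
These limits have sum $1$ by \eqref{eq:mass}, and the value for $a=0$ is the first line of
\eqref{eq:P}. Let $a\ge1$. The type $(a,0)$ contributes $c_qq^{3-4a}$. For $0<j<a/2$, the
type $(a-j,j)$ contributes $c_q(q^{2j+4-4a}+q^{2j+3-4a})$. If $a$ is even, the type
$(a/2,a/2)$ contributes $c_qq^{3-3a}$. Together these give the term $c_qq^{-e}$ once for
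each $e$ with $3a-3\le e\le4a-3$ and $e\ne4a-4$.
\end{proof}

\end{document}
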